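# The exact range of sparse bounds for the discrete spherical maximal function

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge5$ we determine all exponents, including those on the boundary, for which the discrete spherical maximal function on $\mathbb Z^d$ satisfies a sparse bound. The range is strictly larger than the one obtained by Kesler, Lacey and Mena, which they conjectured to be sharp. We also find the exact $\ell^p$-improving range of the dyadic maximal function, and we prove that the full maximal function is of weak type at $p=d/(d-2)$.

## 1. Introduction

Throughout, $d\ge5$ and $p_0=d/(d-2)$. For $n\in\mathbb N$ put
$$A_nf(x)=n^{1-d/2}\sum_{y\in\mathbb Z^d,\ |y-x|^2=n}f(y),\qquad A_*f=\sup_n|A_nf| .$$
A family $\mathcal S$ of cubes in $\mathbb Z^d$ is *sparse* if there are disjoint sets $E_S\subset S$ with $|E_S|\ge\kappa|S|$. Write $\langle f\rangle_{S,p}=(|S|^{-1}\sum_S|f|^p)^{1/p}$. We say that $A_*$ has a *$(p,r)$ sparse bound* if, for all finitely supported $f$ and $g$,
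$$|\langle A_*f,g\rangle|\le C\sup_{\mathcal S}\sum_{S\in\mathcal S}|S|\,\langle f\rangle_{S,p}\langle g\rangle_{S,r}.$$
It is standard that the value of $\kappa\in(0,1)$ is immaterial [LN]; we take $\kappa=3^{-d}/2$. If $1/p+1/r\le1$, the supremum is infinite for all nonzero $f,g$. So only the case $1/p+1/r>1$ has content.

### Previous results

Magyar, Stein and Wainger [MSW] proved that $A_*$ is bounded on $\ell^p$ exactly when $p>p_0$. Ionescu [I] proved restricted weak type at $p_0$. Whether "restricted" can be removed was left open; see the introduction of [H].

Sparse bounds for $A_*$ were first proved by Kesler [K1, K2]. The best result I know of is due to Kesler, Lacey and Mena [KLM]. It gives a sparse bound when $(1/p,1/r)$ lies in the interior of the quadrilateral with vertices $(0,1)$ and
$$Z_0=\Big(\frac{d-2}d,\frac2d\Big),\quad Z_1=\Big(\frac{d-2}d,\frac{d-2}d\Big),\quad Z_2=\Big(\frac{d^3-4d^2+4d+1}{(d-2)(d^2+1)},\frac{d^3-4d^2+6d-7}{(d-2)(d^2+1)}\Big).$$
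It also gives a bound at $Z_1$ for indicator functions. This range is described in [KLM] as conjecturally sharp.

Kesler [K1] showed that the conditions (1.1) below are necessary. The gap between the necessary and the sufficient conditions is pointed out in [K2] and [KLM]. For a single fixed radius, Han and Yang [HY] recently found the sharp $\ell^p\to\ell^{p'}$ range, with an $\varepsilon$-loss in the radius.

### New results

**Theorem 1.** *Let $d\ge5$, $1\le p,r<\infty$ and $1/p+1/r>1$. Then $A_*$ has a $(p,r)$ sparse bound if and only if*
$$\frac1p\le\frac{d-2}d\qquad\text{and}\qquad\frac1r+\frac2{dp}\le1.\tag{1.1}$$

The true region is therefore the triangle with vertices $(0,1)$, $Z_0$ and
$$Z_*=\Big(\frac{d-2}d,\ 1-\frac{2(d-2)}{d^2}\Big).$$
The bound holds for arbitrary functions on both critical edges and at $Z_*$. In every dimension $1/p+1/r$ is larger at $Z_*$ than at any vertex of the quadrilateral of [KLM], so that quadrilateral is not sharp. For $d=5$ we have $Z_1=(0.6,0.6)$, $Z_2\approx(0.590,0.615)$ and $Z_*=(0.6,0.76)$.

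**Theorem 2.** *For $d\ge5$, $A_*$ is bounded from $\ell^{p_0}(\mathbb Z^d)$ to $\ell^{p_0,\infty}(\mathbb Z^d)$.*

In contrast, Stein's spherical maximal function on $\mathbb R^d$ is not of weak type at its critical exponent.

**Theorem 3.** *Let $d\ge5$ and $1\le p\le s\le\infty$. The estimate*
$$\Big\|\sup_{N^2/4<n\le N^2}|A_nf|\Big\|_{\ell^s}\le CN^{d/s-d/p}\|f\|_{\ell^p}$$
*holds uniformly in $N=1,2,4,\dots$ if and only if $p\ge p_0$ and $s\le dp/2$.*

### Method and credit

We begin with a pointwise form of the circle method (§2). The use of Ramanujan sums, and the absorption of the term supported on the sphere itself, come from [KLM]; see also [HY].

At one scale (§3), the main new step is to estimate the minor arcs with the Strichartz inequality on the torus. We combine this with a count of point–sphere incidences. Han and Yang [HY] combine the circle method with incidence counting for a fixed radius. We show that, unless the sets are nearly dense, there is a power saving outside two degenerate situations. This saving is what gives the boundary cases.

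All large scales are treated together (§4). We use a $TT^*$ argument and a moment estimate in the spirit of Bourgain [B], together with the factorization idea of [MSW]. The stopping-time recursion in §6 is the usual one [L].

### Notation and quoted facts

We write $e(t)=e^{2\pi it}$ and $\mathbb T=\mathbb R/\mathbb Z$, and $\|t\|$ is the distance from $t$ to $\mathbb Z$. The letter $N$ denotes a power of $2$ with $N\ge 1$. The divisor function is $\tau$, and $\tau_Q(m)=\#\{1\le j\le Q:j\mid m\}$ for $m\in\mathbb Z$. Implicit constants may depend on $d$, on the exponents and on $\varepsilon$.

Besides the Hardy–Littlewood maximal theorem and Dirichlet's approximation theorem, we use the following facts.

* **(F1)** For $d\ge5$, $\#\{y\in\mathbb Z^d:|y|^2=n\}\asymp n^{d/2-1}$.
* **(F2)** We have $\tau(m)\lesssim m^\varepsilon$. For $\Delta,m\in\mathbb N$, the equation $X^2+\Delta Y^2=m$ has at most $6\tau(m)$ integer solutions.
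* **(F3)** (Gauss sums.) If $a/q$ is reduced and $\xi\in\mathbb Q^d$, the mean of the periodic function $y\mapsto e(a|y|^2/q+\xi\cdot y)$ on $\mathbb Z^d$ has modulus at most $(2/q)^{d/2}$.
* **(F4)** (Bourgain–Demeter [BD, Theorem 2.4].) With $\nu=2(d+2)/d$,
$$\Big\|\sum_{y\in\mathbb Z^d\cap[-2N,2N]^d}c_y\,e(\xi\cdot y+t|y|^2)\Big\|_{L^\nu(\mathbb T^d\times\mathbb T)}\lesssim N^\varepsilon\|c\|_{\ell^2}.$$

## 2. A pointwise circle method

Give $\Omega=(\mathbb Q/\mathbb Z)\times\mathbb R$ the product of counting measure and Lebesgue measure. For $\omega=(a/q,\theta)$ with $a/q$ reduced, set
$$h(\omega)=q\max(1,|\theta|),\qquad t_N(\omega)=\frac aq+\frac\theta{N^2}\in\mathbb T.$$
On the set $\Omega_H=\{H<h\le2H\}$ we have $q\le 2H$ and $|\theta|\le2H/q$. So $\Omega_H$ has measure at most $8H^2$.

**Lemma 2.1.** *Let $1\le Q\le N/4$, $x\in\mathbb Z^d$ and $n\in\mathbb N$. Let $\varphi\ge0$ be finitely supported. Then*
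$$N^2\sum_{|y-x|^2=n}\varphi(y)\lesssim Q\log(2Q)\sum_{|y-x|^2\ne n}\varphi(y)\,\tau_Q(|y-x|^2-n)+\int_{Q<h(\omega)\le N}\Big|\sum_y\varphi(y)e\big(t_N(\omega)|y-x|^2\big)\Big|\,d\omega .$$

*Proof.* Let $\mathfrak M\subset\mathbb T$ be the union of the arcs $|t-a/q|\le Q/(qN^2)$ over reduced fractions with $q\le Q$. These arcs are disjoint, because $Q(q+q')<N^2$. Put $W(m)=\int_{\mathfrak M}e(mt)\,dt$. Then
$$\sum_{|y-x|^2=n}\varphi(y)=\sum_y\varphi(y)W(|y-x|^2-n)+\int_{\mathbb T\setminus\mathfrak M}\sum_y\varphi(y)e\big(t(|y-x|^2-n)\big)\,dt.$$
Since $W(0)\le2Q^2/N^2\le1/8$, the terms of the first sum on the right with $|y-x|^2=n$ can be absorbed into the left side.

The Ramanujan sum $c_q(m)=\sum_{(a,q)=1}e(am/q)$ satisfies $|c_q(m)|\le\sum_{j\mid(q,m)}j$. Hence
$$|W(m)|\le\frac{2Q}{N^2}\sum_{q\le Q}\frac{|c_q(m)|}q\le\frac{2Q}{N^2}(1+\log Q)\,\tau_Q(m).$$
By Dirichlet's theorem, each $t\in\mathbb T$ equals $t_N(\omega)$ for some $\omega$ with $h(\omega)\le N$. If $t\notin\mathfrak M$, then $h(\omega)>Q$. Since $dt=N^{-2}d\theta$, the lemma follows. ∎

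## 3. One scale

In this section $P$ is a cube of side $N$, and $F\subset3P$ and $G\subset P$ are nonempty sets. Each $x\in G$ carries a lattice sphere
$$S_x=\{y\in\mathbb Z^d:|y-x|^2=n(x)\},\qquad 1\le n(x)\le N^2.$$
Put
$$I=\sum_{x\in G}|F\cap S_x|,\qquad\alpha=\frac{|F|}{N^d},\qquad\beta=\frac{|G|}{N^d},\qquad\mu=\frac I{N^{d-2}|G|}.$$
By (F1), $\mu\lesssim1$.

**Lemma 3.1.** *For $1\le Q\le N/4$,*
$$\mu\lesssim N^\varepsilon\big(Q\alpha+Q^{2-d/2}\alpha^{1/2}\beta^{-1/\nu}\big).$$

*Proof.* Translate so that $P=[0,N)^d$, and let $\mathcal E(\xi,t)=\sum_{y\in F}e(\xi\cdot y+t|y|^2)$. Apply Lemma 2.1 with $\varphi=1_F$, use the divisor bound, and sum over $x\in G$. This gives
$$\mu\lesssim N^\varepsilon Q\alpha+\sum_{H=Q,2Q,4Q,\dots}\frac1{N^d|G|}\int_{\Omega_H'}\sum_{x\in G}|\mathcal E(-2tx,t)|\,d\omega,\tag{3.1}$$
where $t=t_N(\omega)$ and $\Omega_H'=\Omega_H\cap\{h\le N\}$.

*Spacing of the points $2tx$.* Fix $\omega=(a/q,\theta)\in\Omega_H'$. We claim that
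$$\#\{m\in\mathbb Z:|m|\le2N,\ \|tm\|\le1/N\}\lesssim N/H.\tag{3.2}$$
For each such $m$ there is an integer $j\equiv am\pmod q$ with $|j/q+m\theta/N^2|\le1/N$. As $q\le N$ and $|\theta|\le N/q$, we have $|j|\le3$. For fixed $j$, the integer $m$ lies in one residue class modulo $q$ and in an interval of length $O(N/\max(1,|\theta|))$. This leaves $O(1+N/h(\omega))=O(N/H)$ choices, which proves (3.2).

Tile $\mathbb T^d$ by cubes $J$ of side $1/N$. Applying (3.2) to differences in each coordinate, we see that each $J$ contains $-2tx$ for $O((N/H)^d)$ points $x\in P$.

The frequencies of $\mathcal E(\cdot,t)$ lie in $[-2N,2N]^d$. So this function is reproduced by convolution with a kernel bounded by $CN^d(1+N\operatorname{dist}(\xi,\mathbb Z^d))^{-d-1}$. Hölder's inequality then gives $\sum_J\sup_J|\mathcal E(\cdot,t)|^\nu\lesssim N^d\int|\mathcal E(\xi,t)|^\nu d\xi$. Therefore
$$\sum_{x\in P}|\mathcal E(-2tx,t)|^\nu\lesssim N^{2d}H^{-d}\int_{\mathbb T^d}|\mathcal E(\xi,t)|^\nu\,d\xi.\tag{3.3}$$

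*Integration in $t$.* The map $t_N$ is at most three-to-one on $\{h\le N\}$. Indeed, suppose two fractions with denominators at most $N$ lie strictly on the same side of $t$, and the farther one $a/q$ satisfies $|t-a/q|\le 1/(qN)$. If $q'$ is the other denominator, then $1/(qq')<1/(qN)$, which is impossible.

Integrating (3.3) and using (F4), we get
$$\int_{\Omega'_H}\sum_{x\in P}|\mathcal E(-2tx,t)|^\nu\,d\omega\lesssim N^{2d+2+\varepsilon}H^{-d}|F|^{\nu/2}.$$
By Hölder's inequality and the identity $(d+2)/\nu=d/2$, the term of (3.1) indexed by $H$ is
$$\lesssim\frac{N^\varepsilon}{N^d|G|}(H^2|G|)^{1-1/\nu}(N^{2d+2}H^{-d})^{1/\nu}|F|^{1/2}=N^\varepsilon H^{2-d/2}\alpha^{1/2}\beta^{-1/\nu}.$$
Since $d\ge5$, the sum over $H$ is dominated by its first term. ∎

**Lemma 3.2.**

1. *We have $I\le|G|+N^{d-1}|F|^2$.*
2. *If $k\in\{1,\dots,d-2\}$ and $I\ge4N^{k-1}|F|$, then $\mu^{k+1}\lesssim N^{k+\varepsilon}\alpha^k$.*

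*Proof.* An affine subspace of dimension $j$ is a graph over some $j$ of the coordinates. Hence it contains at most $N^j$ points of $P$.

(1) The centres of the spheres through two given points lie in a hyperplane. Now sum the inequality $m\le1+\binom m2$ with $m=|F\cap S_x|$ over $x\in G$.

(2) We first recall the standard fact that an affine subspace of dimension $j\ge2$ contains $O(N^{j-2+\varepsilon})$ points of $S_x$. By fixing $j-2$ of the graph coordinates, we may assume $j=2$. We may also assume that the plane contains three points of $S_x$.

These three points are not collinear. By Gram–Schmidt, the direction space of the plane has an orthogonal basis $b_1,b_2\in\mathbb Z^d$ with lengths $O(N^3)$. A point $y\in S_x$ in the plane is determined by the integers $X_i=(y-x)\cdot b_i$. They satisfy
$$(|b_2|^2X_1)^2+|b_1|^2|b_2|^2X_2^2=|b_1|^2|b_2|^4\varrho^2,$$
where $0<\varrho\le N$ is the radius of the circle cut out by the plane. The right side is a fixed positive integer of size $O(N^{20})$. By (F2) there are $O(N^\varepsilon)$ solutions, which proves the fact.

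For $y\in F$ let $G_y=\{x\in G:y\in S_x\}$, and let $F'=\{y\in F:|G_y|\ge2N^{k-1}\}$. The hypothesis gives $\sum_{y\in F'}|G_y|\ge I/2$.

If $y\in F'$, then $G_y$ contains at least $(|G_y|/2)^{k+1}$ affinely independent ordered $(k+1)$-tuples. To see this, choose the points one at a time; each choice must avoid a subspace containing at most $N^{k-1}$ points of $P$.

If $x_0,\dots,x_k$ are affinely independent, subtracting the equations of the spheres shows that $S_{x_0}\cap\dots\cap S_{x_k}$ lies in an affine subspace of dimension $d-k\ge2$. Hence
$$\sum_{y\in F'}|G_y|^{k+1}\lesssim N^{d-k-2+\varepsilon}|G|^{k+1}.$$
By Hölder's inequality, $I^{k+1}\lesssim|F|^kN^{d-k-2+\varepsilon}|G|^{k+1}$. This is the claim. ∎

**Proposition 3.3.** *Let $p_0\le p<\infty$, $1/r=1-2/(dp)$, $\delta>0$ and $C_1\ge1$. There is $\eta>0$ such that, whenever $\alpha\beta\le C_1N^{-\delta}$,*
$$N^{2-d}I\lesssim N^{2-d}|G|+\min(N^{2-d}|F|,|G|)+N^{d-\eta}\alpha^{1/p}\beta^{1/r}.\tag{3.4}$$
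*Here $\eta$ and the implicit constant depend only on $d,p,\delta,C_1$.*

*Proof.* If $I\le2|G|$, the first term suffices. If $I\le4|F|$, the second term suffices, because $\mu\lesssim 1$. So assume
$$I>2|G|,\qquad I>4|F|.\tag{3.5}$$
We shall show that, for some $\eta_0>0$,
$$\mu\lesssim N^{-\eta_0}(\alpha\beta^{-2/d})^{1/p_0}.\tag{3.6}$$
This implies (3.4), since $N^{2-d}I=N^d\beta\mu$ and $\mu\lesssim\mu^{p_0/p}$.

For bounded $N$, (3.6) is trivial. So if (3.6) fails for every $\eta_0>0$, there is a sequence of configurations satisfying the hypothesis and (3.5), with $N\to\infty$ and
$$\mu\ge N^{-o(1)}(\alpha\beta^{-2/d})^{1/p_0}.$$
We have $N^{-d}\le\alpha\le3^d$, $N^{-d}\le\beta\le1$ and $N^{2-d}\le\mu\lesssim1$. After passing to a subsequence,
$$\alpha=N^{-\sigma+o(1)},\qquad\mu=N^{-(d-2)u+o(1)},\qquad\beta=N^{-dv+o(1)},$$
where $0\le\sigma\le d$ and $0\le u,v\le1$. Our assumptions become
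$$\sigma+dv\ge\delta\qquad\text{and}\qquad\sigma\ge du+2v.\tag{3.7}$$
Put $w=1-u-v$. The trivial bound $I\le|F||G|$ gives $\sigma\le(d-2)u+2$. Together with (3.7), this shows $w\ge0$.

*Step 1: the analytic estimate.* Let $\gamma=d^2/(d+2)$. Apply Lemma 3.1 with $Q=\max(1,N^\vartheta/4)$. For every $\vartheta\in[0,1]$ we obtain
$$(d-2)u\ge\min\Big(\sigma-\vartheta,\ \frac{(d-4)\vartheta+\sigma-\gamma v}2\Big).\tag{3.8}$$
The two entries agree at $\vartheta_*=(\sigma+\gamma v)/(d-2)\ge0$.

Suppose $\vartheta_*\le1$. Then (3.8) gives $(d-2)^2u\ge(d-3)\sigma-\gamma v$. Using (3.7), we get
$$(d-4)u+\frac{d^2-2d-12}{d+2}\,v\le0.$$
Both coefficients are positive for $d\ge5$. Thus $u=v=0$, and then $\sigma=0$. This contradicts (3.7).

Hence $\vartheta_*>1$, and at $\vartheta=1$ the minimum in (3.8) is the second entry. With (3.7) this gives $(\gamma-2)v\ge(d-4)(1-u)$. Since $\gamma-2=(d^2-2d-4)/(d+2)$, it follows that
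$$w\le\frac4{d^2-2d-4}(1-u)\le\frac2d(1-u).\tag{3.9}$$

*Step 2: $u<1$.* If $u=1$, then (3.7) forces $\sigma=d$ and $v=0$. That is, $|F|=N^{o(1)}$ and $|G|=N^{d-o(1)}$. But Lemma 3.2(1) and (3.5) give $|G|\le N^{d-1}|F|^2$, a contradiction. So $u<1$, and (3.9) yields
$$1-2w>u\ge0.\tag{3.10}$$

*Step 3: the geometric estimate.* Let $k$ be the largest element of $\{1,\dots,d-2\}$ with $I\ge4N^{k-1}|F|$. It exists by (3.5), and we may assume it is constant along the sequence. Lemma 3.2(2) gives $(k+1)(d-2)u\ge k(\sigma-1)$. By (3.7),
$$(d-2)u\ge k(1-2w).\tag{3.11}$$
Comparing with (3.10), we see that $u>0$ and $k<d-2$.

By the maximality of $k$ we therefore have $I<4N^k|F|$. In terms of exponents, $(d-2)u+dv\ge d-2-k+\sigma$. By (3.7), this gives $k\ge(d-2)w+du$. Substituting into (3.11),
$$(d-2)w(1-2w)\le2u(dw-1).\tag{3.12}$$

Put $z=dw$. The left side of (3.12) is nonnegative and $u>0$, so $z\ge1$. By (3.9), $2u\le2-z$, and in particular $z\le2$. As $d\ge5$, (3.12) implies
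$$\tfrac35z\big(1-\tfrac25z\big)\le(2-z)(z-1),$$
that is, $19z^2-60z+50\le0$. This quadratic has discriminant $-200$, so the inequality is impossible. This proves (3.6). ∎

## 4. Large scales

Given a squared radius $n(x)$, let $N(x)$ be the power of $2$ with $N(x)^2/4<n(x)\le N(x)^2$. Fix $K=6d^2$. In this section $\alpha$ and $\beta$ are upper bounds for densities.

**Proposition 4.1.** *Let $0<\alpha,\beta\le1$, $X=1/(\alpha\beta)$ and $V>0$. Let $F,G\subset\mathbb Z^d$ satisfy $|F|\lesssim\alpha V$ and $|G|\lesssim\beta V$. Suppose that each $x\in G$ has a squared radius $n(x)$ with $N(x)\ge4X^K$, and that*
$$|F\cap B(x,R)|\lesssim\alpha R^d,\qquad|G\cap B(x,R)|\lesssim\beta R^d\qquad(x\in G,\ R\ge N(x)).\tag{4.1}$$
*Then*
$$\sum_{x\in G}A_{n(x)}1_F(x)\lesssim X^{-1/(2d^2)}\,V\beta\,(\alpha\beta^{-2/d})^{1/p_0}.$$

We use the kernels
$$\Gamma_N(z)=N^{-d}e^{-\pi|z|^2/N^2},\qquad\Gamma_{N,\omega}(z)=\Gamma_N(z)\,e\big(t_N(\omega)|z|^2\big).$$

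**Lemma 4.2.** *Let $\omega\in\Omega$ and $h=h(\omega)$. Then, with the supremum over powers of $2$,*
$$\Big\|\sup_{N\ge h}|\Gamma_{N,\omega}*f|\Big\|_2\lesssim h^{-d/2}\log(2h)\,\|f\|_2.$$

*Proof.* Let $\omega=(a/q,\theta)$ and $\zeta=1-2i\theta$. Then $q|\zeta|\asymp h$ and $\operatorname{Re}(1/\zeta)=|\zeta|^{-2}$. Expand
$$e(a|z|^2/q)=\sum_{\ell\bmod q}g_\ell\,e(\ell\cdot z/q),$$
where $|g_\ell|\le(2/q)^{d/2}$ by (F3). By Poisson summation,
$$\widehat{\Gamma_{N,\omega}}(\xi)=\zeta^{-d/2}\sum_{\ell\in\mathbb Z^d}g_\ell\exp(-\pi N^2|\xi-\ell/q|^2/\zeta).$$

Let $\ell(\xi)/q$ be the point of $q^{-1}\mathbb Z^d$ nearest to $\xi$, and let $\rho$ be its distance from $\xi$. Let $T$ be the operator with multiplier $\zeta^{-d/2}g_{\ell(\xi)}$. Then $\|T\|_{2\to2}\lesssim h^{-d/2}$.

Let $L_N$ be convolution with $q^d\Gamma_N1_{q\mathbb Z^d}$. Its multiplier is $\sum_{\ell\in\mathbb Z^d}\exp(-\pi N^2|\xi-\ell/q|^2)$. The Hardy–Littlewood theorem on each coset of $q\mathbb Z^d$ gives
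$$\Big\|\sup_{N\ge q}|L_NTf|\Big\|_2\lesssim h^{-d/2}\|f\|_2.$$

Now let $N\ge h$, and separate the term $\ell=\ell(\xi)$ from the others, for which $|q\xi-\ell|\ge1/2$. The multiplier of $f\mapsto\Gamma_{N,\omega}*f-L_NTf$ is then bounded by a constant times
$$h^{-d/2}\Big(\min\Big(N\rho,\ 1,\ \frac{|\zeta|}{N\rho}\Big)+\frac hN\Big).$$
The sum of these bounds over dyadic $N\ge h$ is $O(h^{-d/2}\log(2h))$, uniformly in $\xi$. Bound the supremum of the differences by their square function and apply Plancherel's theorem. ∎

*Proof of Proposition 4.1.* Put $Q=\alpha^{-1/(d-2)}\beta^{-1/d}$, so that $1\le Q\le X$. Direct computation gives
$$Q^{2-d/2}\alpha^{1/2}\beta^{1/d-1/2}=Q\alpha=(\alpha\beta^{-2/d})^{1/p_0}\,\alpha^{\frac{d-4}{d(d-2)}}\beta^{\frac{d-4}{d^2}}\le X^{-1/d^2}(\alpha\beta^{-2/d})^{1/p_0}.\tag{4.2}$$
It therefore suffices to prove
$$\sum_{x\in G}A_{n(x)}1_F(x)\lesssim X^{3/K}\,V\beta\,Q\alpha.\tag{4.3}$$

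For $x\in G$ define
$$U_\omega f(x)=1_{\{h(\omega)\le N(x)\}}\,(\Gamma_{N(x),\omega}*f)(x).$$
Lemma 2.1, with $N=N(x)$ and $\varphi(y)=1_F(y)\Gamma_N(x-y)$, gives
$$A_{n(x)}1_F(x)\lesssim Q\log(2Q)\sum_{y\in F}\Gamma_N(x-y)\,\tau_Q(|x-y|^2-n(x))+\int_{h>Q}|U_\omega1_F(x)|\,d\omega.\tag{4.4}$$

*Step 1: the divisor term.* Let $m\le N$. Each residue class of $\mathbb Z^d$ modulo $m$ has $\Gamma_N$-mass $O(m^{-d})$. By orthogonality and (F3), the proportion of classes with $|z|^2\equiv n\pmod m$ is at most
$$m^{-1}\sum_{q\mid m}q\,(2/q)^{d/2}\lesssim m^{-1}.$$
Expand $\tau_Q^K$ as a sum over $K$-tuples of divisors, and group the tuples by their least common multiple $m\le Q^K\le N$. Uniformly in $n$, this gives
$$\sum_z\Gamma_N(z)\,\tau_Q(|z|^2-n)^K\lesssim\sum_{m\le Q^K}\frac{\tau(m)^K}m\lesssim Q.$$
By (4.1), $\sum_{y\in F}\Gamma_N(x-y)\lesssim\alpha$. By Hölder's inequality, the first term on the right of (4.4) is
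$$\lesssim Q\log(2Q)\,\alpha^{1-1/K}Q^{1/K}\lesssim X^{3/K}Q\alpha.$$
Its sum over $G$ satisfies (4.3).

*Step 2: very large $H$.* It remains to bound the sum over $H=Q,2Q,4Q,\dots$ of
$$\Sigma_H=\int_{\Omega_H}\sum_{x\in G}|U_\omega1_F(x)|\,d\omega.$$
Lemma 4.2 gives $\Sigma_H\lesssim H^{2-d/2}\log(2H)\,V(\alpha\beta)^{1/2}$. So the terms with $H>X^2$ contribute $O(X^{4-d+1/K}V(\alpha\beta)^{1/2})$. Since $X^{4-d}\le Q^{2-d/2}\beta^{1/d}$, (4.2) shows that this satisfies (4.3).

*Step 3: almost orthogonality for $H\le X^2$.* In this range $N(x)\ge H^{d+3}$ for every $x\in G$. Take $\omega=(a/q,\theta)$ and $\omega'=(a'/q',\theta')$ in $\Omega_H$. Let $D\le4H^2$ be the reduced denominator of $a/q-a'/q'$. We claim that the kernel $\mathcal K$ of $U_\omega U_{\omega'}^*$ satisfies
$$|\mathcal K(x,x')|\lesssim D^{-d/2}\,\Gamma_{4\max(N(x),N(x'))}(x-x').\tag{4.5}$$

Write $N=N(x)$ and $N'=N(x')$. By symmetry assume $N'\le N$. The kernel is either zero or equal to $\sum_y\Pi(y)\Phi(y)$, where
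$$\Pi(y)=e\Big(\frac aq|x-y|^2-\frac{a'}{q'}|x'-y|^2\Big),$$
$$\Phi(y)=\Gamma_N(x-y)\Gamma_{N'}(x'-y)\,e\Big(\frac{\theta|x-y|^2}{N^2}-\frac{\theta'|x'-y|^2}{N'^2}\Big).$$
The function $\Pi$ has period $qq'$ in each coordinate, and its mean is $O(D^{-d/2})$ by (F3). For $b\in[0,qq')^d$, the mean value theorem gives
$$|\Phi(y+b)-\Phi(y)|\lesssim\frac{H^3}{N'}\,\Gamma_{2N}(x-y)\Gamma_{2N'}(x'-y).$$
Replace $y$ by $y+b$ in the sum and average over integer points $b\in[0,qq')^d$. This yields
$$|\mathcal K(x,x')|\lesssim\Big(D^{-d/2}+\frac{H^3}{N'}\Big)\sum_y\Gamma_{2N}(x-y)\Gamma_{2N'}(x'-y).$$
The last sum is $O(\Gamma_{4N}(x-x'))$, and $H^3/N'\le H^{-d}\lesssim D^{-d/2}$. This proves (4.5).

Now let $|g|,|g'|\le1_G$. Sum (4.5) over $G\times G$, summing first over the point with the smaller scale and using (4.1) at the other point. We get
$$|\langle U_\omega^*g,U_{\omega'}^*g'\rangle|\lesssim\beta D^{-d/2}|G|.$$
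By Lemma 4.2, the same quantity is $O(H^{-d}\log^2(2H)|G|)$. The geometric mean of these bounds, with weights $2/d$ and $1-2/d$, is
$$|\langle U_\omega^*g,U_{\omega'}^*g'\rangle|\lesssim H^{2-d+\varepsilon}\beta^{2/d}D^{-1}|G|.\tag{4.6}$$

*Step 4: summation over the fractions.* Fix $q,q'$ and let $m=\operatorname{lcm}(q,q')$. As $a$ and $a'$ run over all residues, $a/q-a'/q'$ covers the cyclic group $m^{-1}\mathbb Z/\mathbb Z$ exactly $qq'/m$ times. This group has at most $D$ elements of each order $D\mid m$. Hence $\sum_{a,a'}D^{-1}\le qq'\tau(m)/m$, and
$$\iint_{\Omega_H\times\Omega_H}\frac{d\omega\,d\omega'}D\le\sum_{q,q'\le2H}\frac{16H^2}{qq'}\cdot\frac{qq'\tau(m)}m\le16H^2\sum_{m\le4H^2}\frac{\tau(m)^3}m\lesssim H^{2+\varepsilon}.\tag{4.7}$$

Let $g_\omega$ be the complex sign of $U_\omega1_F$ on $G$. By (4.6) and (4.7),
$$\Sigma_H=\Big\langle1_F,\int_{\Omega_H}U_\omega^*g_\omega\,d\omega\Big\rangle\lesssim|F|^{1/2}\big(H^{4-d+2\varepsilon}\beta^{2/d}|G|\big)^{1/2}\lesssim H^{2-d/2+\varepsilon}\,V\alpha^{1/2}\beta^{1/2+1/d}.$$
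Take $\varepsilon=1/K$ and sum over $H\ge Q$. By (4.2), the result satisfies (4.3). ∎

## 5. Summing over scales and level sets

Given $n(x)$, let $P(x)$ be the dyadic cube of side $N(x)$ that contains $x$. The sphere $|y-x|^2=n(x)$ lies in $3P(x)$.

**Proposition 5.1.** *Let $p_0\le p<\infty$ and $1/r=1-2/(dp)$. Let $E$ be a dyadic cube, and let $f,g\ge0$ be supported in $3E$. Let $Y\subset E$, and suppose that each $x\in Y$ has a squared radius $n(x)$ with $P(x)\subset E$. Assume that*
$$\langle f\rangle_{3P,p}\le1,\qquad\langle g\rangle_{3P,r}\le1\tag{5.1}$$
*for every dyadic cube $P$ such that $P(x)\subset P\subset E$ for some $x\in Y$. Then*
$$\sum_{x\in Y}g(x)A_{n(x)}f(x)\lesssim|E|.$$

*Proof.* Assume $Y\neq\emptyset$, so that (5.1) holds for $P=E$. Let
$$F_0=\{y\in3E:f(y)\le1\},\qquad F_i=\{2^{i-1}<f\le2^i\}\quad(i\ge1).$$
Partition $Y$ into sets $G_j$, $j\ge0$, in the same way according to the size of $g$. For every cube $P$ as in (5.1),
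$$|F_i\cap3P|\lesssim2^{-ip}|P|,\qquad|G_j\cap3P|\lesssim2^{-jr}|P|.\tag{5.2}$$
Moreover,
$$\sum_i2^{ip}|F_i|+\sum_j2^{jr}|G_j|\lesssim|E|.\tag{5.3}$$
We must bound
$$\sum_{i,j\ge0}2^{i+j}\sum_{x\in G_j}A_{n(x)}1_{F_i}(x).$$
Put $X_{ij}=2^{ip+jr}$, and split the inner sum according to whether $N(x)\ge4X_{ij}^K$.

*Large scales.* Apply Proposition 4.1 to $F_i$ and $\{x\in G_j:N(x)\ge4X_{ij}^K\}$, with $\alpha=2^{-ip}$, $\beta=2^{-jr}$ and $V=|E|$.

Hypothesis (4.1) follows from (5.2). If $R$ is at most the side of $E$, use the smallest dyadic cube $P\ni x$ of side at least $R$, for which $B(x,R)\subset3P$. Otherwise use $P=E$.

The inner sum is also trivially $O(\beta|E|)$. Take the geometric mean of the two bounds, with weight $p_0/p$ on that of Proposition 4.1. With $c=p_0/(2d^2p)$, this part of the inner sum is
$$\lesssim X_{ij}^{-c}\,|E|\,\alpha^{1/p}\beta^{1/r}=X_{ij}^{-c}\,2^{-i-j}|E|.$$
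The total contribution of the large scales is therefore $O(|E|)$.

*Small scales.* Let $G_{j,P}=\{x\in G_j:P(x)=P\}$. These sets partition $G_j$. We sum over triples $(i,j,P)$ such that $P$ has side $N<4X_{ij}^K$ and both $F_i\cap3P$ and $G_{j,P}$ are nonempty. For such a triple, (5.2) gives
$$2^i\lesssim N^{d/p},\qquad2^j\lesssim N^{d/r}.\tag{5.4}$$
It also shows that the product of the densities of these two sets is $\lesssim X_{ij}^{-1}\lesssim N^{-1/K}$. So Proposition 3.3 applies with $\delta=1/K$. Using (5.2) in its last term, the small scales contribute at most a constant times $T_1+T_2+T_3$, where
$$T_1=\sum2^{i+j}N^{2-d}|G_{j,P}|,$$
$$T_2=\sum2^{i+j}\min\big(N^{2-d}|F_i\cap3P|,\ |G_{j,P}|\big),$$
$$T_3=\sum N^{-\eta}|P|.$$

For $T_1$, (5.4) and $p\ge p_0$ give $\sum_i2^i\lesssim N^{d/p}\le N^{d-2}$. Hence $T_1\lesssim\sum_j2^j|G_j|\lesssim|E|$.

For $T_3$, (5.4) allows $O(\log^2(2N))$ pairs $(i,j)$ for each $P$. Hence $T_3\lesssim|E|\sum_NN^{-\eta}\log^2(2N)\lesssim|E|$.

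For $T_2$, consider first the triples with $2^i\le2^{j(r-1)}$. Using the second entry of the minimum, they contribute $O(\sum_j2^{jr}|G_j|)=O(|E|)$.

For the remaining triples we have $2^j\lesssim\min(2^{i/(r-1)},N^{d/r})$. Use the first entry of the minimum, and sum over $j$ and over the cubes $P$ of side $N$. These triples contribute
$$\lesssim\sum_i2^i|F_i|\sum_NN^{2-d}\min\big(2^{i/(r-1)},N^{d/r}\big).$$
Since $r/(r-1)=dp/2$, the two entries of this minimum agree at $N=2^{ip/2}$. Below that value the summand is $N^{2-2/p}$, which increases geometrically. Above it the summand decreases geometrically. So the sum over $N$ is $O(2^{i(p-1)})$, and (5.3) gives $T_2\lesssim|E|$. ∎

## 6. Proofs of the theorems

Let $M$ be the uncentred Hardy–Littlewood maximal operator over cubes, and let $M_pf=(M|f|^p)^{1/p}$.

### Proof of Theorem 1

*Sufficiency.* The averages $\langle g\rangle_{S,r}$ increase with $r$. So we may assume $p\ge p_0$ and $1/r=1-2/(dp)$. We may also assume $f,g\ge0$ and, after a translation, $\operatorname{supp}g\subset[0,\infty)^d$.

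For $x\in\operatorname{supp}g$ choose $n(x)$ with $A_*f(x)=A_{n(x)}f(x)$. Some dyadic cube $E_0$ contains all the cubes $P(x)$. For a dyadic cube $E$ put
$$\mathcal B(E)=\sum_{x\in\operatorname{supp}g,\ P(x)\subset E}g(x)A_{n(x)}f(x).$$
Then $\mathcal B(E_0)=\langle A_*f,g\rangle$, and $\mathcal B(E)$ involves only the values of $f$ and $g$ on $3E$.

Suppose $\mathcal B(E)\ne0$. Let $\mathcal P(E)$ consist of the maximal dyadic cubes $P\subset E$ such that
$$\langle f\rangle_{3P,p}>C_0\langle f\rangle_{3E,p}\qquad\text{or}\qquad\langle g\rangle_{3P,r}>C_0\langle g\rangle_{3E,r}.$$
If $C_0=C_0(d)$ is large, the weak $(1,1)$ inequality for $M$ gives $\sum_{P\in\mathcal P(E)}|P|\le|E|/2$.

Let $Y$ be the set of $x\in\operatorname{supp}g$ such that $P(x)\subset E$ and $P(x)$ lies in no cube of $\mathcal P(E)$. Proposition 5.1 applies to $Y$ and the functions $f1_{3E}/(C_0\langle f\rangle_{3E,p})$ and $g1_{3E}/(C_0\langle g\rangle_{3E,r})$. It gives
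$$\mathcal B(E)\le C|E|\,\langle f\rangle_{3E,p}\langle g\rangle_{3E,r}+\sum_{P\in\mathcal P(E)}\mathcal B(P).$$

Iterate this inequality, starting from $E_0$. The process ends because the side lengths decrease. For the cubes $E$ that occur, the sets $E\setminus\bigcup\mathcal P(E)$ are pairwise disjoint and have size at least $|E|/2=\kappa|3E|$. So the cubes $3E$ form a sparse family, and the sparse bound follows.

*Necessity* (due to Kesler [K1]). Suppose the supports of $f$ and $g$ lie in $B(0,N)$ and are at distance at least $N/2$. A cube meeting both supports has side $\gtrsim N$. A sparse family contains $O(1)$ such cubes in each dyadic range of side lengths. As $1/p+1/r>1$, a sparse bound implies
$$|\langle A_*f,g\rangle|\lesssim N^{d(1-1/p-1/r)}\|f\|_p\|g\|_r.$$

* Taking $f=1_{\{0\}}$ and $g=1_{\{N/2<|x|\le N\}}$ gives $N^2\lesssim N^{d-d/p}$.
* Taking $f=1_{\{|y|=N\}}$ and $g=1_{\{0\}}$ gives $1\lesssim N^{d-2/p-d/r}$, by (F1).

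Letting $N\to\infty$ yields (1.1). ∎

### Proof of Theorem 2

We use the standard passage from sparse bounds to weak type [CCDO]. Let $1/r=1-2/(dp_0)$. Then $p_0<2$ and $r<2$, and Theorem 1 gives a $(p_0,r)$ sparse bound.

By monotone convergence we may assume that $f\ge0$ is finitely supported and $\|f\|_{p_0}=1$. Let $G$ be a finite nonempty subset of $\{A_*f>\lambda\}$. Put
$$\Lambda=C|G|^{-1/p_0},\qquad G'=G\cap\{M_{p_0}f\le\Lambda\}.$$
If $C$ is large, then $|G'|\ge|G|/2$.

Every cube $S$ that meets $G'$ satisfies $\langle f\rangle_{S,p_0}\le\min(M_{p_0}f(x),\Lambda)$ for all $x\in S$. By the sparse bound and the disjointness of the sets $E_S$,
$$\lambda|G|\lesssim\sum_x\min(M_{p_0}f(x),\Lambda)\,M_r1_G(x)\le\|\min(M_{p_0}f,\Lambda)\|_2\,\|M_r1_G\|_2.$$
The first norm is $O(\Lambda^{1-p_0/2})$, because $M_{p_0}$ is of weak type $(p_0,p_0)$ and $p_0<2$. The second is $O(|G|^{1/2})$, because $r<2$. Hence $\lambda|G|\lesssim|G|^{1-1/p_0}$, that is, $|G|\lesssim\lambda^{-p_0}$. ∎

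### Proof of Theorem 3

Write $\mathcal A_Nf=\sup_{N^2/4<n\le N^2}|A_nf|$. Testing the estimate on $1_{\{0\}}$ gives $N^{2-d+d/s}\lesssim N^{d/s-d/p}$, so $p\ge p_0$. Testing it on $1_{\{|y|=N\}}$ gives $1\lesssim N^{d/s-2/p}$, so $s\le dp/2$.

Conversely, the case $p=\infty$ follows from (F1). Let $p_0\le p<\infty$, and let $E$ be a dyadic cube of side $N$. Apply Proposition 5.1 with $Y=E$ and with maximizing squared radii $n(x)\in(N^2/4,N^2]$. Then $P(x)=E$ for all $x$, so (5.1) concerns only the cube $E$. By homogeneity and duality,
$$\langle\mathcal A_Nf\rangle_{E,dp/2}\lesssim\langle f\rangle_{3E,p}.$$
For $s\le dp/2$, Hölder's inequality gives
$$\|\mathcal A_Nf\|_{\ell^s(E)}\lesssim N^{d/s-d/p}\|f\|_{\ell^p(3E)}.$$
Take the $\ell^s$ sum over $E$. Since $p\le s$ and the cubes $3E$ have bounded overlap, the theorem follows. ∎
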